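\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bff}{{\mathbf f}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Circle diffeomorphisms with breaks whose renormalization has an elliptic island}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
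We show that renormalization of circle diffeomorphisms with two breaks need not be hyperbolic, even when the combinatorics is periodic. For any two breaks of the same sign, however weak, we find a quadratic irrational rotation number for which the renormalization operator has an elliptic fixed point and rigidity fails. For generic sizes of breaks this point is surrounded by KAM curves. As a result, there is an open set of maps in which the rotation number alone forces the arc between the breaks to have invariant measure exactly $1/2$. The corresponding topological class carries two real moduli of smooth conjugacy, on which renormalization acts as an area-preserving twist map.
\end{abstract}

\section{Introduction}

Let $T$ be an orientation-preserving homeomorphism of the circle $\R/\Z$ that is a $C^{2+\nu}$ diffeomorphism, $0<\nu<1$, on each of the closed arcs between finitely many points $\xi_j$, its breaks. We call $c_j=T'(\xi_j+)/T'(\xi_j-)$ the size of the break, and the sign of $\log c_j$ its sign. If the rotation number of $T$ is irrational, then $T$ is topologically conjugate to a rotation and has a single invariant probability measure $\mu$, see~\cite{Herman}. Two such maps are `break equivalent' if some conjugacy between them takes breaks to breaks of the same size. For $d$ breaks of given sizes, a class of break equivalence is thus described by $d$ numbers, its `combinatorics': the rotation number and the $\mu$-measures of $d-1$ arcs between the breaks. The rigidity problem asks whether break equivalent maps are smoothly conjugate.

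For one break the answer is known. Renormalizations converge to a hyperbolic horseshoe of fractional-linear maps~\cite{KhKh,KT,KY}, and the conjugacy is $C^1$ for all rotation numbers of bounded type and for almost all rotation numbers~\cite{KT,KKM}.

For several breaks, much depends on the product of the sizes. Maps with different products can only be conjugate by a singular function~\cite{DMS}. When the product is~$1$, break equivalence implies $C^1$ conjugacy for bounded~\cite{CS} and for typical~\cite{BT} combinatorics. In the same setting Teplinsky~\cite{T15} constructed a map with four breaks on distinct trajectories that is absolutely continuously conjugate to a rotation. Thus break equivalence is not necessary for absolute continuity of a conjugacy.

When the product is not~$1$, the renormalizations remain nonlinear. Ghazouani and Khanin~\cite{GK} showed that they approach a $2d$-dimensional family of piecewise fractional-linear maps, on which renormalization is symplectic, and Teplinsky~\cite{T26} found a time-reversing duality on such families. The expected picture is a horseshoe with $d$ unstable directions, which change the combinatorics, and $d$ stable ones, which give rigidity. Goncharuk, Gorbovickis and Yampolsky~\cite{GGY} have recently established hyperbolicity for rotation numbers of bounded type and sufficiently small breaks. They deduced rigidity under a separation condition that every periodic combinatorics satisfies, and they consider it likely that hyperbolicity persists for large breaks.

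In this paper we show that it does not. The picture fails already for two breaks and periodic combinatorics. For \emph{every} pair of sizes $c_0,c_1>1$ we find a rotation number $\rho=[2k,1,2k,1,\dots]$ such that renormalization of maps with $\mu([\xi_0,\xi_1])=1/2$ has a fixed point with two non-real eigenvalues on the unit circle. This combinatorial class contains maps whose conjugacy is singular (Theorem~\ref{th:nonrigid}). So break equivalence is not sufficient for absolute continuity either, even under the strongest arithmetic assumptions.

For generic sizes we also describe what takes the place of rigidity. The fixed point is surrounded by an elliptic island, and this has two consequences. First, the position of the second break is locked. There is an open set of maps, with no symmetry or other constraint imposed, in which every map with rotation number $\rho$ satisfies $\mu([\xi_0,\xi_1])=1/2$ exactly (Theorem~\ref{th:locking}). The combinatorial class therefore has codimension one there, instead of two. Second, the renormalizations of each of these maps follow an orbit of an area-preserving map of a disc. Maps that follow the same orbit are smoothly conjugate, and for almost every pair of orbits the conjugacy is singular (Theorem~\ref{th:moduli}).

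Failure of rigidity for bounded combinatorics is known for some other systems, such as Lorenz maps, see~\cite{MW,MPW}. In our case the geometry stays bounded, and the mechanism is a conservative one. The symplectic point of view is due to~\cite{GK}. Our coordinates adapt Penner's $\lambda$-lengths and their Ptolemy relation~\cite{Penner} to non-projective maps. KAM theory has been applied to mapping classes acting on compact character varieties in~\cite{Brown,FGLM}.

In Section~2 we write down the renormalization operator, find its elliptic fixed point, construct the maps and state the theorems. Section~3 contains their proofs and some comments.

\section{Construction}

Fix an integer $k\ge1$ and numbers $c_0,c_1>1$. The index $j$ is always taken modulo~2. Our rotation number is
$$
\rho=[2k,1,2k,1,\dots],\qquad 2k\rho(1+\rho)=1 .
$$
We begin with a map $F$ of four variables. It will turn out to be the renormalization operator over one period of this continued fraction.

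Given positive numbers $z=(x_{0,j},x_{1,j})_{j=0,1}$, put
\begin{equation}\label{eq:rec}
x_{r+1,j}=\frac{x_{r,j}^2-1}{x_{r-1,j}}\quad(1\le r\le k+1),\qquad a_j=x_{k+1,j},\quad b_j=-x_{k+2,j},
\end{equation}
$$
\omega=\frac{a_0a_1}{b_0b_1},\qquad w_j=c_j^{-1/2}\omega,\qquad W=(1-w_0)(1-w_1).
$$
Let $\D$ be the open set where $x_{r,j}>1$ for $1\le r\le k$, $a_j<1$ and $w_j<1$. On $\D$ we have $a_j,b_j>0$, and we define $F(z)=(x'_{0,j},x'_{1,j})_{j=0,1}$ by
\begin{equation}\label{eq:F}
x'_{0,j}=\frac1{b_j\sqrt W},\qquad x'_{1,j}=\frac{(c_0c_1)^{-1/4}\,a_j}{b_0b_1\sqrt W}.
\end{equation}
Distances and derivatives are always taken in the coordinates $\log x_{r,j}$.

The map $F$ preserves the form $\sum_jd\log x_{0,j}\wedge d\log x_{1,j}$. Indeed, by~(\ref{eq:rec}) this form equals $\sum_jd\log a_j\wedge d\log b_j$. By~(\ref{eq:F}) its pull-back is
$$
\sum_j\bigl(-d\log b_j-\tfrac12d\log W\bigr)\wedge(d\log a_j-d\log b_{1-j}),
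$$
which is the same, because $W$ is a function of $\omega$.

Also, $F$ commutes with the interchange of $x_{r,0}$ and $x_{r,1}$, even if $c_0\ne c_1$. Hence it preserves the plane $\Sigma$ of `symmetric' points, for which we drop the index $j$. At a symmetric point $DF=A_+\oplus A_-$, where $A_+$ acts on the symmetric variations, $A_-$ acts on the antisymmetric ones, and $\det A_\pm=1$.

\begin{lemma}\label{lem:cone}
At any fixed point in $\Sigma\cap\D$, the eigenvalues of $A_+$ are $\Lambda>1$ and $\Lambda^{-1}$. Every other point of its unstable curve in $\Sigma$ eventually leaves $\D$.
\end{lemma}

\begin{proof}
Take two points of $\Sigma\cap\D$, and let $\delta_r$ be the difference of the values of $\log|x_r|$. By the mean value theorem, $\delta_{r+1}+\delta_{r-1}=\chi_r\delta_r$, where $\chi_r>2$ for $r\le k$ and $\chi_{k+1}<0$. Similarly, for the images,
$$
\delta_0'=-\delta_{k+2}+\Gamma(\delta_{k+1}-\delta_{k+2}),\qquad \delta'_1-\delta'_0=\delta_{k+1}-\delta_{k+2},\qquad\Gamma>0 .
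$$
Any solution of these linear relations with $\delta_1\ge\delta_0\ge0$ satisfies $\delta_{k+1}\ge\delta_1$ and $-\delta_{k+2}\ge\delta_k\ge\delta_1$. Thus the vector $(\delta_0,\delta_1-\delta_0)$ is multiplied by a matrix with all entries at least~1. The same holds for $A_+$. This gives the first claim, and shows that the expanding eigenvector is positive.

Along an orbit on the unstable curve that stays in $\D$, both $\delta_0$ and $\delta_1-\delta_0$, measured from the fixed point, would tend to $+\infty$, or both to $-\infty$. The first is impossible since $x_1'/x_0'=\sqrt{w_0w_1}<1$, and the second since $x_1>1$.
\end{proof}

Write $\theta_j=\frac14\log c_j$, $S_j=\sinh\theta_j$ and $H_j=\cosh\theta_j$.

\begin{lemma}\label{lem:elliptic}
For any $c_0,c_1>1$ there are $k\le1+S_0^{-1}+S_1^{-1}$ and a fixed point $z_*\in\Sigma\cap\D$ at which $A_-$ has eigenvalues $e^{\pm i\varphi}$ with $0<\varphi<\pi/2$.
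\end{lemma}

\begin{proof}
We may assume $\theta_0\le\theta_1$. Put $S=\sinh\lambda$, $H=\cosh\lambda$, and look for a fixed point of the form
$$
x_r=S^{-1}\sinh\bigl((k+1-r)\lambda+\alpha\bigr),\qquad0<\alpha<\lambda .
$$
This sequence solves~(\ref{eq:rec}) and satisfies $x_r^2+x_{r+1}^2-2Hx_rx_{r+1}=1$. Moreover, $x_r>1$ for $r\le k$ and $0<a<1$. Set $x_0/x_1=e^u$ and $a/b=e^v$. Then $(x_0x_1)^{-1}=2(\cosh u-H)$, $(ab)^{-1}=2(\cosh v+H)$ and $w_j=e^{2(v-\theta_j)}$. The fixed point conditions $x_1/x_0=(c_0c_1)^{-1/4}a/b$ and $(x_0b)^{-2}=W$ become
\begin{equation}\label{eq:uv}
u+v=\theta_0+\theta_1,\qquad(\cosh u-H)(\cosh v+H)=\sinh(\theta_0-v)\sinh(\theta_1-v).
\end{equation}
Given the first equation, the second is equivalent to
\begin{equation}\label{eq:uv2}
\cosh u-\cosh v=H-H_0H_1/H .
\end{equation}

These equations determine $u$ and $v$ as functions of $\lambda$. The function $u$ is strictly increasing, and $(u,v)=(\theta_1,\theta_0)$ at $\lambda=\theta_1$. So for $\lambda>\theta_1$ we have $v<\theta_0$, that is, $w_j<1$, and then $u>\lambda$ by~(\ref{eq:uv}). Define $\alpha\in(0,\lambda)$ and $\phi>0$ by
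$$
\sinh\alpha=e^v\sinh(\lambda-\alpha),\qquad \sinh(\phi+\lambda)=e^u\sinh\phi .
$$
We obtain a fixed point whenever $(\phi-\alpha)/\lambda=k$. As $\lambda\downarrow\theta_1$, we have $u-\lambda\to0$, so $\phi\to\infty$. As $\lambda\to\infty$, we have $e^{u-\lambda}\to(1-e^{-\theta_0-\theta_1})^{-1}>1$, so $\phi$ stays bounded. Hence for every $k\ge1$ there is a largest solution $\lambda_k>\theta_1$, and $\lambda_1>\lambda_2>\dots$.

Now we compute the trace of $A_-$. By~(\ref{eq:F}), $A_-(\delta_0,\delta_1)=(-\delta_{k+2},\delta_{k+1})$, where $\delta_r$ solves the linearization of~(\ref{eq:rec}). Put $K_r=\coth((k+1-r)\lambda+\alpha)$. Varying $\alpha$ and $\lambda$ gives the solutions $K_r$ and $(k+1-r)K_r-H/S$. Their determinant at the places $r$ and $s$ is
$$
[r,s]=(r-s)K_rK_s+(K_s-K_r)H/S .
$$
We have $[0,1]=-1$, so $\delta_r=[1,r]\delta_0-[0,r]\delta_1$ and $\tr A_-=-[1,k+2]-[0,k+1]$. Substitute
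$$
SK_0=H-e^{-u},\quad SK_1=e^u-H,\quad SK_{k+1}=H+e^{-v},\quad SK_{k+2}=-H-e^v .
$$
By~(\ref{eq:uv}) and~(\ref{eq:uv2}), $S^2(K_0K_{k+1}+K_1K_{k+2})=-2S_0S_1$, and therefore
$$
\tr A_-=\frac{2}{S^2}\bigl(R-(k+1)S_0S_1\bigr),\qquad R=H(\sinh u+\sinh v)>0 .
$$
The identity $(\sinh u+\sinh v)^2=(\cosh u-\cosh v)^2+2\cosh(u+v)-2$ gives
$$
R^2=(S^2+S_0S_1)^2+(S_0+S_1)^2 .
$$

The function $J(\lambda)=R-S^2$ is thus decreasing, and its values lie between $S_0S_1$ and $S_0S_1+S_0+S_1$. Take the least $k$ with $(k+1)S_0S_1>J(\lambda_k)$. Then $kS_0S_1\le J(\lambda_k)$: this is clear for $k=1$, and for $k>1$ it follows from $J(\lambda_{k-1})<J(\lambda_k)$. This inequality gives the bound on $k$. Since $S_0S_1<S^2$, we also get $0<R-(k+1)S_0S_1<S^2$, that is, $0<\tr A_-<2$.
\end{proof}

Next we attach a circle map $T_z$ to every $z\in\D$. Take two segments $I_j=[0,x_{1,j}+1]$, and define $\eta_j\in(0,x_{1,j})$ by
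\begin{equation}\label{eq:eta}
\frac{\eta_j(x_{1,j}-1)}{x_{1,j}-\eta_j}=x_{2,j}^2 .
\end{equation}
On $[0,x_{1,j}]\subset I_j$, let $T_z$ be the fractional-linear map that sends the points $0,\eta_j,x_{1,j}$ to $1,x_{1,j},x_{1,j}+1$. Glue $[x_{1,j},x_{1,j}+1]\subset I_j$ to $[0,1]\subset I_{1-j}$ by an increasing fractional-linear map. The result is a circle with a projective structure, and $T_z$ is a homeomorphism of it, smooth away from the points $\xi_j=0\in I_j$.

The ratio of the derivatives of a gluing map at its two ends can be any positive number. We choose it so that the break at $\xi_j$ has size $c_j$. Finally, we identify this circle with $\R/\Z$ by a $C^\infty$ diffeomorphism that depends smoothly on $z$.

From now on, $k$ and $z_*$ are those of Lemma~\ref{lem:elliptic}, and $T_*=T_{z_*}$. Two maps with two breaks are considered close if their break points are close and their branches, after affine reparametrization, are close in $C^{2+\nu}$. We call the breaks `antipodal' if $\mu([\xi_0,\xi_1])=1/2$; in this case they lie on distinct trajectories. Maps with rotation number $\rho$, equal sizes and antipodal breaks are break equivalent. By `the conjugacy' between them we mean the one that matches the breaks with the same index.

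\begin{theorem}\label{th:nonrigid}
Let $c_0,c_1>1$ be arbitrary. The map $T_*$ has rotation number $\rho$ and antipodal breaks, and its renormalizations converge to the non-hyperbolic fixed point $z_*$. Every neighbourhood of $T_*$ contains a map that is break equivalent to $T_*$ by a singular conjugacy.
\end{theorem}

\begin{theorem}\label{th:locking}
There is a closed set $\E\subset(1,\infty)^2$, locally contained in algebraic curves, with the following property. If $(c_0,c_1)\notin\E$, then $T_*$ has a neighbourhood $\U$ in the space of all maps with two breaks such that every $T\in\U$ with rotation number $\rho$ has antipodal breaks.
\end{theorem}

The $n$th renormalization $z_n(T)$ of a map $T$ is defined in Subsection~\ref{sub:meas}. Let $\U_*$ be the set of those $T\in\U$ that have rotation number $\rho$ and sizes $c_0,c_1$. By Theorem~\ref{th:locking}, all these maps are break equivalent.

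\begin{theorem}\label{th:moduli}
Let $(c_0,c_1)\notin\E$, and let $\U$ be small enough. There are a two-dimensional disc $\W\subset\D$, on which $F$ acts as an area-preserving homeomorphism, and a continuous map $\Pi:\U_*\to\W$ whose image contains a neighbourhood of $z_*$ in $\W$, such that:
\begin{enumerate}
\item[(a)] $|z_n(T)-F^n(\Pi(T))|\to0$ exponentially fast;
\item[(b)] if $\Pi(T)=\Pi(\tilde T)$, then the conjugacy between $T$ and $\tilde T$ is a $C^{1+\beta}$ diffeomorphism for some $\beta>0$;
\item[(c)] for almost every $(z,\tilde z)\in\W\times\W$, the conjugacy between any $T\in\Pi^{-1}(z)$ and any $\tilde T\in\Pi^{-1}(\tilde z)$ is singular.
\end{enumerate}
Moreover, $\U_*$ contains a continuum of maps with pairwise singular conjugacies.
\end{theorem}

\section{Proof Of The Claims}

\subsection{Renormalization Basics}

We identify $T$ with its lift to $\R$, and number the breaks so that $\xi_0<\xi_1<\xi_2=\xi_0+1$ and $\xi_{i+2}=\xi_i+1$. Unless stated otherwise, $T$ has rotation number $\rho$. It ranges over a family in which $1/T'$ and the $C^{2+\nu}$ norms of the branches are bounded, and all constants are uniform over this family.

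Denjoy's inequality~\cite[Ch.~VI]{Herman} states that $|\log(T^q)'|\le\operatorname{Var}\log T'$ for every denominator $q$ of a convergent of $\rho$. So adjacent arcs of $\mu$-measure $\|q\rho\|$ have comparable lengths. As $\rho$ is of bounded type, the linearizing map is quasisymmetric. We will use this in the following form.
\begin{itemize}
\item[(G)] If $I\subset I'$ are arcs and $\mu(I)/\mu(I')$ is bounded below, then so is $|I|/|I'|$. Also, $|I|\le C\mu(I)^{\beta_0}$ for some $\beta_0>0$.
\end{itemize}

We index the trajectories of the breaks by the lattice $\Z^2$. For $\bv=(i,t)$ put
$$
X_\bv=T^t\xi_i,\qquad t(\bv)=t,\qquad\psi(\bv)=i/2+t\rho,\qquad[\bv]=i\bmod2 .
$$
We call $[\bv]$ the class of $\bv$, and speak of even and odd vectors accordingly. If $\mu([\xi_0,\xi_1])=1/2+\Delta$, then the signed $\mu$-distance from $X_\bv$ to $X_{\bv+\be}$ is
\begin{equation}\label{eq:mudist}
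\psi(\be)\ \text{ for even }\be,\qquad\psi(\be)+(-1)^{[\bv]}\Delta\ \text{ for odd }\be .
\end{equation}
We say that $\be$ is `positive' if $X_{\bv+\be}>X_\bv$ for all $\bv$. It is enough to check this for one $\bv$ in each class.

Define even vectors $\bm_n$ and odd vectors $\bp_n$ by
$$
\bm_0=(0,1),\quad\bp_0=(1,0),\qquad\bp_{n+1}=\bp_n-k\bm_n,\quad\bm_{n+1}=\bm_n-2\bp_{n+1}.
$$
Then $\psi(\bm_n)=\rho\sigma^n$ and $\psi(\bp_n)=\sigma^n/2$, where $\sigma=\rho/(1+\rho)$. For $n\ge1$, the numbers $t(\bm_n)$ and $-t(\bp_n)$ are positive and comparable to $\sigma^{-n}$. We call level $n$ `admissible' if $\bm_n$ and $\bp_n$ are positive, that is, if $|\Delta|<\sigma^n/2$. The breaks are antipodal if and only if all levels are admissible.

Put $\be_r=\bp_n+(1-r)\bm_n$, so that $\be_1=\bp_n$ and $\be_{k+1}=\bp_{n+1}$. Euclid's algorithm for $\psi$ leads from $(\bm_n,\bp_n)$ to $(\bm_{n+1},\bp_{n+1})$ through the following bases of $\Z^2$, which we call the bases of level $n$:
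$$
(\bm_n,\be_1),\ \dots,\ (\bm_n,\be_{k+1}),\ (\bm_n-\bp_{n+1},\bp_{n+1}).
$$
For $n\ge1$, each of these bases $(\be,\bff)$ has $t(\be)>0>t(\bff)$.

At a break, let $T'$ denote the geometric mean of the one-sided derivatives. For $\bv=(i,t)$ define $D_\bv=(T^t)'(\xi_i)$ by the chain rule, and put
$$
\langle\bv,\bw\rangle=\frac{X_\bw-X_\bv}{\sqrt{D_\bv D_\bw}},\qquad \bv^+=\bv+(0,1).
$$
Let $c(x)=T'(x+)/T'(x-)$. Suppose that $X_\bv<X_\bw$ and no break lies strictly between these points. By Taylor's formula,
\begin{equation}\label{eq:step}
\langle\bv^+,\bw^+\rangle=\langle\bv,\bw\rangle\left(\frac{c(X_\bv)}{c(X_\bw)}\right)^{1/4}\exp O\bigl(|X_\bw-X_\bv|^{1+\nu}\bigr).
\end{equation}
The `weights' of a vector $\be$ are the two numbers
$$
L_j(\be)=\langle\bv,\bv+\be\rangle,\qquad\text{where }[\bv]=j,\quad\max\{t(\bv),t(\bv+\be)\}=0 .
$$
Put $\kappa=\sigma^{\beta_0\nu}$. At level $n$, the sign $\approx$ means that the ratio of the two sides is $\exp O(\kappa^n)$.

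Let $(\be,\bff)$ be a basis of level $n$ with $t(\be)>0>t(\bff)$, made of positive vectors. Take $\bv_0$ of class $j$ with $t(\bv_0)=-t(\be)$, and put
$$
\bv_e=\bv_0+\be,\quad\bv_f=\bv_0+\bff,\quad\bv_1=\bv_0+\be+\bff,\qquad j'=[\bv_e],\quad j''=[\bv_f].
$$
Denote the corresponding points by $X_0,X_e,X_f,X_1$. Let $\Cr_j^{(s)}$ be the cross-ratio
$$
\frac{(X_f-X_0)(X_1-X_e)}{(X_e-X_0)(X_1-X_f)}
$$
evaluated on their images under $T^s$, and let $\Cr_j=\Cr_j^{(1)}$. Note that $\Cr_j>1$ if and only if $X_e<X_f$.

\begin{lemma}\label{lem:ptolemy}
For $1\le s\le t(\be)-t(\bff)$ we have
$$
\Cr_j^{(s)}\approx c_{j'}^{1/2}\,\frac{L_j(\bff)L_{j'}(\bff)}{L_j(\be)L_{j''}(\be)} .
$$
Moreover,
\begin{align*}
c_{j'}^{1/2}L_j(\be+\bff)L_{j'}(\bff-\be)&\approx L_j(\be)L_{j''}(\be)(\Cr_j-1)&&\text{if }\Cr_j>1,\\
L_j(\be+\bff)L_{j''}(\be-\bff)&\approx L_j(\be)L_{j''}(\be)(1-\Cr_j)&&\text{if }\Cr_j<1 .
\end{align*}
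\end{lemma}

\begin{proof}
Let $\bv=\bv_0+p\be+q\bff$. If $p,q\ge1$, then $X_\bv\ge X_1$, and if $p,q\le0$, then $X_\bv\le X_0$. If $p\ge1$ and $q\le0$, then $t(\bv)\ge t(\bv_e)=0$. If $p\le0$ and $q\ge1$, then $t(\bv)\le t(\bv_f)$. In each case, equality holds only for the corresponding vertex. Hence, for $0\le s<t(\be)-t(\bff)$, the only breaks in $T^s[X_0,X_1]$ are the images of $X_e$, $X_0$ and $X_1$ at the moments $s=0$, $t(\be)$ and $-t(\bff)$ respectively.

These $O(\sigma^{-n})$ segments have $\mu$-measure $O(\sigma^n)$, so they cover the circle with bounded multiplicity. By~(G), the errors in~(\ref{eq:step}) along them add up to $O(\kappa^n)$. Thus
\begin{gather*}
\langle\bv_0^+,\bv_f^+\rangle\approx L_j(\bff),\qquad\langle\bv_f^+,\bv_1^+\rangle\approx L_{j''}(\be),\qquad\langle\bv_0^+,\bv_1^+\rangle\approx L_j(\be+\bff),\\
\langle\bv_0^+,\bv_e^+\rangle\approx c_{j'}^{-1/4}L_j(\be),\qquad\langle\bv_e^+,\bv_1^+\rangle\approx c_{j'}^{1/4}L_{j'}(\bff).
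\end{gather*}
Likewise, $\langle\bv_e^+,\bv_f^+\rangle\approx c_{j'}^{1/4}L_{j'}(\bff-\be)$ if $X_e<X_f$, and $\langle\bv_f^+,\bv_e^+\rangle\approx c_{j'}^{-1/4}L_{j''}(\be-\bff)$ if $X_f<X_e$.

A cross-ratio does not change when differences are replaced by brackets. This gives the first formula for $s=1$. It extends to the other $s$ by~(\ref{eq:step}), because the factors that appear at the endpoints cancel. The last two formulas follow from the identity
$$
\langle\bv_0^+,\bv_1^+\rangle\langle\bv_e^+,\bv_f^+\rangle=\langle\bv_0^+,\bv_e^+\rangle\langle\bv_f^+,\bv_1^+\rangle(\Cr_j-1).\qedhere
$$
\end{proof}

\subsection{Measurements}\label{sub:meas}

If level $n\ge1$ is admissible, put $M_n=\sqrt{L_0(\bm_n)L_1(\bm_n)}$ and
$$
\hat x_{r,j}=c_j^{1/4}L_j(\be_r)/M_n,\qquad z_n(T)=(\hat x_{0,j},\hat x_{1,j})_{j=0,1}.
$$
We call $z_n(T)$ the $n$th renormalization of $T$. It is measured on the first return map of depth $2n$, in the usual count by partial quotients. Write $c=(c_0,c_1)$ and $Z_n(T)=(z_n(T),c)$; in this subsection the sizes are allowed to vary.

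\begin{proposition}\label{prop:pseudo}
(a) Let $K$ be a compact subset of $\{(z,c):z\in\D\}$, and let $n$ be large. If level $n$ is admissible and $Z_n(T)\in K$, then level $n+1$ is admissible, and
$$
z_{n+1}(T)=F(z_n(T))+O(\kappa^n).
$$

(b) Let $n_i\to\infty$, let level $n_i$ be admissible for $T_i$, and let $Z_{n_i}(T_i)\to(z,c)$ with $z\in\Sigma$. Then $z\in\D$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:ptolemy} to the bases of level $n$ one after another, as long as they are positive. For $(\bm_n,\be_r)$ we have $j'=j$ and $j''=1-j$. So
\begin{equation}\label{eq:cr}
\Cr_j\approx\hat x_{r,j}^2,\qquad\text{and}\qquad \hat x_{r-1,j}\hat x_{r+1,j}\approx\Cr_j-1\quad\text{if }\Cr_j>1 .
\end{equation}
If $r\le k$ and $\Cr_0,\Cr_1>1$, then the next basis is positive. For $r=k+1$ the next basis is positive if $\Cr_0,\Cr_1<1$. In that case
$$
\hat x_{k,j}\hat b_j\approx1-\Cr_j,\qquad\text{where }\ \hat b_j=c_j^{-1/4}L_{1-j}(\bm_n-\bp_{n+1})/M_n .
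$$
Put $\hat a_j=\hat x_{k+1,j}$. For the last basis we have $j'=j''=1-j$, and the lemma gives
$$
\Cr_j\approx c_j^{-1/2}\,\frac{\hat a_0\hat a_1}{\hat b_0\hat b_1}.
$$
If both these numbers are less than~1, then $\bm_{n+1}$ is positive and
\begin{equation}\label{eq:Lm}
L_{1-j}(\bm_{n+1})\approx(c_0c_1)^{1/4}\,\hat b_0\hat b_1(1-\Cr_j)L_{1-j}(\bm_n).
\end{equation}

(a) By induction on $r$, the measured quantities differ by $O(\kappa^n)$ from those computed from $z_n(T)$ by~(\ref{eq:rec}). So all the required inequalities hold. By~(\ref{eq:Lm}), $M_{n+1}\approx(c_0c_1)^{1/4}b_0b_1\sqrt W\,M_n$. The vectors $\be_0$ and $\be_1$ of level $n+1$ are $\bm_n-\bp_{n+1}$ and $\bp_{n+1}$. Their weights are $L_j(\bm_n-\bp_{n+1})\approx c_{1-j}^{1/4}b_{1-j}M_n$ and $L_j(\bp_{n+1})\approx c_j^{-1/4}a_jM_n$. This gives~(\ref{eq:F}).

(b) Consider one step, with a positive basis $(\be,\bff)$. By~(\ref{eq:mudist}), for at least one $j$ the $\mu$-distance from $X_e$ to $X_f$ has the sign of $\psi(\bff-\be)$ and modulus at least $|\psi(\bff-\be)|$. This modulus is comparable to $\mu([X_0,X_1])$. By~(G), for this $j$ the number $\Cr_j-1$ has the required sign and is bounded away from zero.

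In the first $k+1$ steps, $\Cr_0$ and $\Cr_1$ have the same limit $x_r^2$, because $z$ is symmetric. So this limit lies strictly on the required side of~1, the next basis is positive for large $i$, and we may continue. In the last step $\be-\bff$ is even, so the estimate holds for both $j$. Hence $w_0,w_1<1$.
\end{proof}

\begin{proposition}\label{prop:model}
If $F^n(z)\in\D$ for all $n\ge0$, then $T_z$ has rotation number $\rho$ and antipodal breaks, and $z_n(T_z)=F^n(z)+O(\kappa^n)$.
\end{proposition}

\begin{proof}
Let us compute the brackets in the projective charts $I_j$. Here $D_\bv$ stands for the length, in the chart, of the image under $T_z^t$ of the unit tangent vector at $\xi_i$. Since $(gx-gy)^2=g'(x)g'(y)(x-y)^2$ for a fractional-linear map $g$, a bracket does not depend on the chart containing the segment, and~(\ref{eq:step}) holds with no error. Every segment used in the proof of Lemma~\ref{lem:ptolemy} is free of interior breaks or is the image of such a segment, so it lies in a chart. Thus the lemma holds exactly for these brackets, with no assumption on the rotation number.

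Take the lift with $\xi_j<T_z\xi_j<\xi_{j+1}$, and consider level $0$. The cross-ratio of the points $\xi_j,T_z\xi_j,\xi_{j+1},T_z\xi_{j+1}$, which are $0,1,x_{1,j},x_{1,j}+1$ in $I_j$, equals $x_{1,j}^2$. By~(\ref{eq:step}) it also equals $c_j^{1/2}L_j(\bp_0)^2/M_0^2$. So $\hat x_{1,j}=x_{1,j}$. The basis $(\bm_0,\be_2)$ is positive and has $t(\be_2)=-1$. Its cross-ratio is the left-hand side of~(\ref{eq:eta}), so $\hat x_{2,j}=x_{2,j}$.

From here on, the proof of Proposition~\ref{prop:pseudo}(a) runs with exact equalities. It shows that all $\bm_n$ and $\bp_n$ are positive, and that the $n$th renormalization computed in the charts is $F^n(z)$. Positivity of the even vectors $\bm_n$ and $2\bp_n$ forces the rotation number to be $\rho$, and then $\Delta=0$. Finally, the smooth change to the coordinate of $\R/\Z$ multiplies the weights of level $n$ by $\exp O(\kappa^n)$.
\end{proof}

\subsection{Differentiability}

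In this subsection $T$ and $\tilde T$ have rotation number $\rho$, the same sizes and antipodal breaks. Their renormalizations $z_n$ and $\tilde z_n$ are assumed to lie in a compact subset of $\D$ for large $n$. We denote the conjugacy by $h$, so that $h(X_\bv)=\tilde X_\bv$.

\begin{proposition}\label{prop:smooth}
If $|z_n-\tilde z_n|$ decays exponentially, then $h$ is a $C^{1+\beta}$ diffeomorphism for some $\beta>0$.
\end{proposition}

\begin{proof}
Increase $\kappa<1$ so that $|z_n-\tilde z_n|=O(\kappa^n)$. By~(\ref{eq:Lm}), there are constants $K_0,K_1>0$ with $\tilde L_j(\bm_n)\approx K_j^2L_j(\bm_n)$. Consequently,
\begin{equation}\label{eq:K}
\tilde L_j(\be)\approx K_jK_{j+[\be]}L_j(\be)
\end{equation}
whenever $\be$ is a vector of a basis of level $n$, or the sum of its two vectors. Put $y_\bv=K_{[\bv]}^{-1}(D_\bv/\tilde D_\bv)^{1/2}$.

Let $\mathcal P_N$ be the partition of the circle by the points $X_\bv$ with $-N<t(\bv)\le0$. For large $N$ there is a basis $(\be,\bff)$, of some level $n$, with $\max\{t(\be),-t(\bff)\}<N\le t(\be)-t(\bff)$. By the three-distance theorem, every element $[X_\bv,X_\bw]$ of $\mathcal P_N$ has $\bw-\bv\in\{\be,\bff,\be+\bff\}$. The images of this element meet no break until one of its endpoints does. So $\langle\bv,\bw\rangle\approx L_{[\bv]}(\bw-\bv)$, as in the proof of Lemma~\ref{lem:ptolemy}, and~(\ref{eq:K}) gives
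\begin{equation}\label{eq:slope}
\frac{h(X_\bw)-h(X_\bv)}{X_\bw-X_\bv}\approx\frac1{y_\bv y_\bw}.
\end{equation}

Suppose that in $\mathcal P_{N+1}$ this element is split by a point $X_\bu$. Adding the increments of $h$ over the two parts and using~(\ref{eq:slope}) three times, we get
$$
(X_\bw-X_\bv)\,y_\bu\approx(X_\bu-X_\bv)\,y_\bw+(X_\bw-X_\bu)\,y_\bv .
$$
Let $y^{(N)}$ be the piecewise linear function that takes the values $y_\bv$ at the points of $\mathcal P_N$. We have shown that $y^{(N+1)}\approx y^{(N)}$ on the elements that are split, and these functions are equal elsewhere. The element containing a given point is split a bounded number of times per level. Hence $\log y^{(N)}$ converges uniformly to a continuous function $\log y$, with error $O(\kappa^n)$.

By~(\ref{eq:slope}), $h'=y^{-2}$. By~(G), the lengths of the elements of $\mathcal P_N$ are bounded below by a geometric sequence in $n$. So the Lipschitz constants of $y^{(N)}$ grow at most exponentially in $n$, and $y$ is H\"older continuous.
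\end{proof}

The next argument is of the same kind as Kakutani's criterion for product measures.

\begin{proposition}\label{prop:singular}
If $\sum_n|z_n-\tilde z_n|^2=\infty$, then $h'=0$ almost everywhere.
\end{proposition}

\begin{proof}
By~(\ref{eq:cr}), $z_n$ is, up to $O(\kappa^n)$, a Lipschitz function of the four cross-ratios $\Cr_j^{(s)}$ of the bases $(\bm_n,\be_1)$ and $(\bm_n,\be_2)$. For each of them, $s$ can be chosen freely in a range of length comparable to $\sigma^{-n}$.

Let $\mathcal Q_n$ be the partition by the points $X_\bv$ with $|t(\bv)|\le\sigma^{-n}$. Since $2\rho$ is of bounded type, its elements have $\mu$-measure comparable to $\sigma^n$. So there is an integer $l$ with the following property: for every $I\in\mathcal Q_{n-l}$, each of the four cross-ratios is attained on a quadruple of points of $\mathcal Q_{n+l}$ lying in $I$.

Consider the probability vectors $(|I'|/|I|)$ and $(|hI'|/|hI|)$, indexed by the elements $I'\subset I$ of $\mathcal Q_{n+l}$. By~(G), their dimension is bounded and their entries are bounded below. The cross-ratios are therefore Lipschitz functions of these vectors, and the distance between the two vectors is at least $C^{-1}|z_n-\tilde z_n|-C\kappa^n$. It follows that the sums $s_n=\sum_{I\in\mathcal Q_n}\sqrt{|I|\,|hI|}$ satisfy
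$$
s_{n+l}\le\bigl(1-C^{-1}|z_n-\tilde z_n|^2+C\kappa^{2n}\bigr)s_{n-l}.
$$
The series in the hypothesis diverges along some residue class modulo $2l$, so $\inf_n s_n=0$. But $\int\sqrt{h'}\le s_n$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Stability}

Near a symmetric fixed point, let $y\in\R^2$ and $q\in\R^2$ be the antisymmetric and the symmetric parts of the deviation from this point. By symmetry, $F$ has the form
$$
y'=A_-y+B(y,q)+E(y,y,y)+\dots,\qquad q'=A_+q+Q(y,y)+\dots,
$$
where $y'$ is odd in $y$ and $q'$ is even in $y$. Suppose that the eigenvalues of $A_-$ have modulus~1. By Lemma~\ref{lem:cone}, the equation
$$
G(A_-y,A_-y)=A_+G(y,y)+Q(y,y)
$$
has a unique quadratic solution $G$. There is a local centre manifold $q=G(y,y)+O(|y|^3)$ of any prescribed finite smoothness~\cite{HPS}. On it, $F$ acts by
\begin{equation}\label{eq:centre}
y\mapsto A_-y+N(y,y,y)+O(|y|^4),
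\end{equation}
where $N$ is the symmetric trilinear map with $N(y,y,y)=B(y,G(y,y))+E(y,y,y)$. The symplectic form restricts to an invariant area form on this manifold.

At $z_*$ the eigenvalues $e^{\pm i\varphi}$ are not roots of unity of order at most~4. If $y_\pm$ are the eigenvectors, then the first Birkhoff coefficient of~(\ref{eq:centre}) is a non-zero multiple of $\det(N(y_+,y_+,y_-),y_-)$.

\begin{lemma}\label{lem:twist}
There is a closed set $\E\subset(1,\infty)^2$, locally contained in algebraic curves, outside which the first Birkhoff coefficient at $z_*$ is non-zero.
\end{lemma}

\begin{proof}
\underline{Step 1: reduction.} By Lemma~\ref{lem:elliptic}, $k$ is locally bounded, so it suffices to treat one value of $k$. The map $F$ depends on the sizes only through
$$
\gamma=(\gamma_1,\gamma_2)=\bigl(c_0^{-1/2}+c_1^{-1/2},\,(c_0c_1)^{-1/4}\bigr),
$$
since $W=1-\gamma_1\omega+\gamma_2^2\omega^2$. Running~(\ref{eq:rec}) backwards, regard $\Phi=x_0b$ and $\Psi=x_1/a$ as rational functions of $(a,b)$. By~(\ref{eq:F}), a point is fixed if and only if its two pairs $(a_j,b_j)$ give the same values of $\Phi$ and $\Psi$, and
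\begin{equation}\label{eq:gamma}
\gamma_2=b_0b_1\Psi/\Phi,\qquad\gamma_1=(1-\Phi^{-2})/\omega+\gamma_2^2\omega .
\end{equation}

In particular, the symmetric fixed points are parametrized by $(a,b)$, and $\gamma$, $A_\pm$ and $N$ are rational functions of these parameters. Fix a real vector $y_0\ne0$ and take $y_\pm=(A_--e^{\mp i\varphi})y_0$. The product
$$
\mathcal B=\det(N(y_+,y_+,y_-),y_-)\cdot\det(N(y_-,y_-,y_+),y_+)
$$
is symmetric in the two eigenvalues, so it is a rational function of $(a,b)$. At an elliptic point it vanishes exactly when the Birkhoff coefficient does. If $\mathcal B\not\equiv0$, then its zeros, and the corresponding sizes, lie on algebraic curves.

It is therefore enough to find one symmetric fixed point in $\D$ at which $A_-$ is a non-trivial Jordan block with a fixed vector $y_1$, and
\begin{equation}\label{eq:nondeg}
\det(N(y_1,y_1,y_1),y_1)\ne0 .
\end{equation}
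Indeed, at such a point $\mathcal B\ne0$ for $y_0\notin\R y_1$.

\underline{Step 2: a family of non-symmetric fixed points.} Put $\zeta=b/a=e^\eta$ and $\tau=(1-a^2-b^2)/(ab)$. Then $a^{-2}=1+\tau\zeta+\zeta^2$ and $x_{r-1}+x_{r+1}=\tau x_r$. Hence $x_{k+1-r}=U_ra+U_{r-1}b$, where $U_0=1$, $U_1=\tau$ and $U_{r+1}=\tau U_r-U_{r-1}$. In particular, $U_r=\tau^r(1+O(\tau^{-2}))$. We obtain
$$
\Psi=U_k+\zeta U_{k-1},\qquad\Phi=U_k-a^2\Psi,\qquad1-\Phi/\Psi=\zeta U_{k-1}/\Psi+a^2 .
$$
Use $\eps=\Psi^{-1/k}$ and $\eta$ as coordinates, both of them small. All remainders below are analytic. We have $\tau^{-1}=\eps+\zeta\eps^2/k+O(\eps^3)$, and so
$$
g(\eps,\eta):=\frac{1-\Phi/\Psi}{\eps}=\zeta+\zeta^{-1}+\eps\Bigl(\frac{\zeta^2+1}{k}-\zeta^2-1-\zeta^{-2}\Bigr)+O(\eps^2).
$$

Two pairs with the same $\eps$ and with $\eta=\bar\eta\pm s$ form a fixed point when $g(\eps,\bar\eta+s)=g(\eps,\bar\eta-s)$. Dividing this equation by $\sinh s$ and applying the implicit function theorem, we find a solution
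$$
\bar\eta=-\frac\eps k\cosh s+O(\eps^2),
$$
analytic in $(\eps,s^2)$. For it, $\omega=e^{-2\bar\eta}$, $b_0b_1=\eps+O(\eps^2)$ and $\Phi^{-2}=O(\eps^2)$. So~(\ref{eq:gamma}) gives
$$
\gamma_1=1-\frac{2\eps}k\cosh s+O(\eps^2),\qquad\gamma_2=\eps+O(\eps^2).
$$
At $s=0$, the Jacobian of $\gamma$ with respect to $(s^2,\eps)$ is $-\eps/k+O(\eps^2)$, which is non-zero for small $\eps>0$.

Fix such an $\eps$. The point with $s=0$ is symmetric, and it lies in $\D$. Indeed, $\tau>2$ gives the inequalities for $x_r$ and $a$. The numbers $c_j^{-1/2}$ are the roots of $X^2-\gamma_1X+\gamma_2^2$, so they are real and positive, and one of them is $O(\eps^2)$. Since $W>0$, both $w_j$ are less than~1.

\underline{Step 3: non-degeneracy.} As $A_+$ is hyperbolic, the symmetric fixed point depends analytically on $\gamma$ near this point, so $\gamma$ and $(\eps,\eta)$ are equivalent local parameters for it. The operator $A_--I$ sends $(\delta_0,\delta_1)$ to minus the variation of $(\log\Phi,\log\Psi)$. Hence $2-\tr A_-=\det(A_--I)$ is a non-vanishing multiple of $\partial_\eta g$. Since $\partial_\eta^2g=2+O(\eps)$, this function of $\gamma$ has a simple zero along the curve $s=0$. By Step~2, the direction $\partial\gamma/\partial(s^2)$ is transversal to that curve. So the derivative $A'$ of $A_-$ in this direction has $\tr A'\ne0$.

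Along the family of Step~2 we have $y=sy_1+s^3y_3+\dots$ with $y_1\ne0$. We measure $q$ from the symmetric fixed point with the same $\gamma$. The fixed point equations give first $A_-y_1=y_1$, then $q=s^2G(y_1,y_1)+O(s^4)$, and then
$$
(A_--I)y_3+A'y_1+N(y_1,y_1,y_1)=0 .
$$
In a basis that begins with $y_1$, the only entry of $A_--I$ that can be non-zero is the upper right one, say $d$. Differentiating $\det(A_--I)=2-\tr A_-$ gives $d\,A'_{21}=\tr A'\ne0$. So $d\ne0$, and the second component of $N(y_1,y_1,y_1)$ is $-A'_{21}\ne0$. This is~(\ref{eq:nondeg}).
\end{proof}

We use Moser's twist theorem~\cite{Moser62,Moser73} in the following form. Let a sufficiently smooth area-preserving map of the plane have an elliptic fixed point with no resonance of order at most~4 and with a non-zero first Birkhoff coefficient. Then every neighbourhood of this point contains an invariant closed curve surrounding it, on which the map is conjugate to an irrational rotation. This curve persists under perturbations that are small in a sufficiently high $C^r$ norm and preserve a nearby area form.

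Fix sizes $c_*\notin\E$, together with the corresponding $k$ and $z_*$. We let $F$ act on the pairs $Z=(z,c)$, leaving $c$ unchanged. The fixed point persists for $c$ near $c_*$. So the derivative of $F$ at $Z_*=(z_*,c_*)$ is the direct sum of $A_+$, a rotation, and the identity of $\R^2$.

Choose local coordinates $Z=(Y,q)\in\R^4\times\R^2$, with origin at $Z_*$, in which this derivative is block diagonal and the centre manifold is $q=0$. Let $F_0$ be the restriction of $F$ to the centre manifold. Moser's theorem, applied in each slice $c=\text{const}$, gives invariant discs $\W_c$ whose union is an arbitrarily small neighbourhood of $Y=0$. Thus the origin is Lyapunov stable for $F_0$.

Fix $\kappa_1$ with $\max\{\kappa,\Lambda^{-1}\}<\kappa_1<1$, and a small $\epsilon>0$ with $(1+\epsilon)\kappa_1<1$. In a small closed box $V$ around the origin,
\begin{equation}\label{eq:box}
|q'-A_+q|\le\epsilon|q|,\qquad|Y'-F_0(Y)|\le\epsilon|q| .
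\end{equation}
We extend $F_0$ from this box to $\R^4$ so that $F_0$ and $F_0^{-1}$ are $(1+\epsilon)$-Lipschitz.

\begin{proposition}\label{prop:trap}
For every sufficiently small box $V$ there are $n_0$ and a neighbourhood $\U$ of $T_*$ such that, for every $T\in\U$ with rotation number $\rho$, all levels are admissible and $Z_n(T)\in V$ for $n\ge n_0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:model}, $Z_n(T_*)\to0$. Choose $n_0$ so large that Proposition~\ref{prop:pseudo}(a) applies to $V$ and that $Z_n(T_*)$ lies in the interior of $V$ for $n\ge n_0$. Suppose that the claim fails for a sequence $T_i\to T_*$.

Each fixed level is admissible near $T_*$, and $Z_n$ is continuous at $T_*$. So there are $n_i\to\infty$ such that $Z_n(T_i)\in V$ for $n_0\le n\le n_i$ and $Z_{n_i}(T_i)\to0$. As long as $Z_n(T_i)\in V$, the next level is admissible. Hence there is a first $N=N_i\ge0$ with $Z_{n_i+N+1}(T_i)\notin V$, and $N_i\to\infty$.

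Write $(Y_n,q_n)=Z_{n_i+n}(T_i)$ for $0\le n\le N$. This sequence starts within $\eps_i$ of the origin and follows $F$ with errors at most $\eps_i\kappa^n$, where $\eps_i\to0$. Sum the contracted component of $q_n$ from the moment $0$, and the expanded one from the moment $N$. For small $\epsilon$, the first inequality in~(\ref{eq:box}) gives
\begin{equation}\label{eq:q}
|q_n|\le C\bigl(\eps_i\kappa_1^n+\kappa_1^{N-n}\bigr).
\end{equation}
So $Y_n$ follows $F_0$ with errors of the same size. Let $\bar Y_n$ be the orbit of $F_0$ that agrees with $Y_n$ at $n=\lfloor N/2\rfloor$. Summing the errors in both directions from this moment, we get
$$
|Y_n-\bar Y_n|\le C\bigl(\eps_i\kappa_1^n+\kappa_1^{N-n}\bigr)+C\bigl((1+\epsilon)\kappa_1\bigr)^{N/2}.
$$
In particular, $\bar Y_0\to0$ as $i\to\infty$. By Lyapunov stability, $\max_n|\bar Y_n|\to0$.

Pass to a subsequence along which $Z_{n_i+N_i+l}(T_i)\to\hat Z_l$ for every $l\le1$. The limit is an orbit of $F$ with $\hat Z_1\ne0$ and $|\hat Z_l|\le C\kappa_1^{|l|}$ for $l\le0$. Such an orbit lies on the strong unstable manifold of $Z_*$. This manifold is one-dimensional and unique, so it is the unstable curve of $z_*$ in $\Sigma$.

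By Proposition~\ref{prop:pseudo}(b), $\hat Z_1$ lies in $\D$. By Proposition~\ref{prop:pseudo}(a), the next level is admissible for large $i$, and $Z_{n_i+N_i+2}(T_i)$ converges to the symmetric point $F(\hat Z_1)$. Repeating these two steps, we see that the whole forward orbit of $\hat Z_1$ stays in $\D$. This contradicts Lemma~\ref{lem:cone}.
\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem~\ref{th:nonrigid}]
The first statement follows from Lemma~\ref{lem:elliptic} and Proposition~\ref{prop:model}.

For the second, we use an argument that goes back to Birkhoff. Keep the sizes fixed, and take a small closed disc $\mathcal K_0$ around $z_*$ in the centre manifold. Let $\mathcal K_n$ be the set of its points whose first $n$ iterates stay in $\mathcal K_0$. If these compact sets shrank to $\{z_*\}$, we would have $\mathcal K_{n+1}=F^{-1}(\mathcal K_n)$ for large $n$. They would then all have the same positive area, which is impossible. So some $z\ne z_*$ has its whole forward orbit in $\mathcal K_0$.

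Let $y_n$ be the antisymmetric part of $F^n(z)$. In a norm preserved by $A_-$, formula~(\ref{eq:centre}) gives $|y_{n+1}|\ge|y_n|(1-C|y_n|^2)$. If $\sum|y_n|^2$ were finite, then $|y_n|$ would be bounded below, which is absurd. By Proposition~\ref{prop:model}, $T_z$ is break equivalent to $T_*$ and $\sum|z_n(T_z)-z_n(T_*)|^2=\infty$. By Proposition~\ref{prop:singular}, the conjugacy is singular. The map $T_z$ tends to $T_*$ as $\mathcal K_0$ shrinks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:locking}]
Take $\E$ from Lemma~\ref{lem:twist} and $\U$ from Proposition~\ref{prop:trap}. Since all levels are admissible, $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:moduli}]
Let $\W=\W_{c_*}$ be an invariant disc inside the box where~(\ref{eq:box}) holds. Apply Proposition~\ref{prop:trap} to a much smaller box. For $T\in\U_*$ write $Z_n(T)=(Y_n,q_n)$, $n\ge n_0$. The estimate~(\ref{eq:q}), now with $N\to\infty$, gives $|q_n|\le C\kappa_1^n$. Hence $|Y_{n+1}-F_0(Y_n)|\le C\kappa_1^n$.

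Since $(1+\epsilon)\kappa_1<1$, the points $F_0^{-n}(Y_n)$ converge, uniformly in $T$. Their limit $\Pi(T)$ depends continuously on $T$. It is the only point with $|Y_n-F_0^n(\Pi(T))|=O(\kappa_1^n)$. Its orbit lies in $\W$ for large $n$, and so for all $n$. This proves~(a).

For $z\in\W$ close to $z_*$ we have $T_z\in\U_*$ and $\Pi(T_z)=z$, by Proposition~\ref{prop:model}. So the image of $\Pi$ contains a neighbourhood of $z_*$. Statement~(b) follows from~(a) and Proposition~\ref{prop:smooth}.

By~(a) and Proposition~\ref{prop:singular}, the conjugacy is singular whenever the distance between the orbits of $\Pi(T)$ and $\Pi(\tilde T)$ does not tend to zero. By Poincar\'e's recurrence theorem for $F\times F$, this is the case for almost every pair of points of $\W$, which proves~(c). It is also the case for any two distinct points of an invariant curve given by Moser's theorem. The maps $T_z$, with $z$ on one such curve close to $z_*$, form the required continuum.
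\end{proof}

\begin{remark}
The reflection $x\mapsto-x$ inverts the sizes and replaces $\rho$ by $1-\rho$. So all three theorems also hold for $c_0,c_1<1$.
\end{remark}

\begin{remark}
For $k=1$ the main phenomena can be checked by hand. The values $(x_0,x_1,a,b)=(65/8,\,9/4,\,1/2,\,1/3)$ give a symmetric fixed point for the sizes determined by~(\ref{eq:gamma}), which are about $7.39$ and $116.5$. At this point $\tr A_-=162/65-2/3\in(0,2)$.

There are also explicit non-symmetric fixed points. If $S_0S_1>1/2$, then the equation
$$
X^2-(1-c_0^{-1/2})(1-c_1^{-1/2})X+(c_0c_1)^{-1/2}=0
$$
has two distinct roots $a_0^2,a_1^2\in(0,1)$. Setting $x_{1,j}=1/a_{1-j}$ and $x_{2,j}=a_j$, we get a fixed point with $w_0+w_1=1$. Together with a symmetric fixed point, it yields two break equivalent maps with a singular conjugacy, by Propositions~\ref{prop:model} and~\ref{prop:singular}. For equal sizes the condition reads $c_j>7+4\sqrt3$.
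\end{remark}

\begin{remark}
For every $T$ close to $T_*$ there is exactly one small $t$ for which $T+t$ has rotation number $\rho$. By Theorem~\ref{th:locking}, this single adjustment also makes the breaks antipodal, wherever they were moved by the perturbation. In the hyperbolic regime of~\cite{GGY}, two parameters are needed for this. There is no conflict with~\cite{GGY}, where the permitted size of the breaks depends on the combinatorics. Theorem~\ref{th:nonrigid} shows that this dependence cannot be removed.
\end{remark}

\begin{remark}
We do not know whether $\E$ can be taken empty. The construction says nothing about two breaks of opposite signs.
\end{remark}

\end{document}
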